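\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fL}{\mathfrak{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\prim}{\operatorname{prim}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\title{Hopf structures on free algebras and\\ Lie algebras of cohomological dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

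\begin{document}

\maketitle

\begin{abstract}
Aliniaeifard and Thiem showed that a free graded cocommutative Hopf algebra is determined by its graded dimensions. This paper removes the grading. Over any field of characteristic zero, a cocommutative Hopf algebra that is free as an algebra is freely generated by primitive elements, so it is determined by its rank. We deduce this from a Lie analogue of the Stallings--Swan theorem: in characteristic zero, every Lie algebra of cohomological dimension one is free. This answers a question of Bourbaki in that characteristic.
\end{abstract}

\section{Introduction}

Many Hopf algebras in combinatorics are free as algebras, and freeness leaves little room for the coproduct. In characteristic zero, Aliniaeifard and Thiem \cite[Theorem 12]{AT} proved that two free graded connected cocommutative Hopf algebras are isomorphic exactly when their graded dimensions agree. Andrews, Gagnon, G\'elinas, Schlums and Zabrocki \cite{AGGSZ} then described the dimension sequences, subalgebras and quotients that occur. There are related results of Foissy \cite{Fo} for free and cofree Hopf algebras, of Kuhn \cite{Ku} in positive characteristic, and of Yu and Zhou \cite{YZ} for coideal subalgebras. All of these results assume a grading.

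Without a grading one cannot correct the generators degree by degree, and the problem becomes a question about Lie algebras: if the enveloping algebra $U(L)$ is free, must $L$ be free? Such an $L$ has cohomological dimension at most one. Groups of cohomological dimension one are free by Stallings \cite{St} and Swan \cite{Sw}, and Bourbaki \cite[Chapitre II, \S2, footnote to Exercice 9]{Bo} asked whether the same holds for Lie algebras. Feldman \cite{Fe} proved it for two generators, and Seregin \cite{Se} studied the one-relator case. Mikhalev, Umirbaev and Zolotykh \cite{MUZ} found counterexamples in characteristic $p>2$. The question in characteristic zero is recorded as open in \cite{Zu} and, more recently, in \cite{Kua}.

We show that over every field $k$ of characteristic zero, and with no finiteness hypothesis,
\[
\cd(L)\leq 1\quad\text{if and only if}\quad L\text{ is a free Lie algebra}
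\]
(Theorem \ref{MainLie}). It follows that every cocommutative Hopf structure on a free algebra $k\langle X\rangle$ is isomorphic to the one in which the elements of $X$ are primitive (Theorem \ref{MainHopf}). The main ingredients are as follows.
\begin{description}
\item[Section \ref{Modules}.] A finitely presented module over a free Lie algebra that has a non-inner symmetry is built from modules induced from subalgebras of smaller rank.
\item[Section \ref{Linear}.] A Lie algebra of cohomological dimension one is free if it is obtained from a free one by adjoining solutions of finitely many linear equations. This includes HNN extensions.
\item[Section \ref{Short}.] A finitely generated Lie algebra of cohomological dimension one has a finite dimensional subspace $W$ such that a subalgebra $B$ is free as soon as $B\cap W$ generates a free Lie algebra.
\end{description}
The last result gives a minimal counterexample, all of whose proper subalgebras are free. Such a Lie algebra is an HNN extension of a free one, and the second result applies.

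The paper is organized as follows. Section \ref{Prelim} fixes notation and lists the standard results we use. Section \ref{Factors} detects free factors with cocycles, extending a method of Mikhalev and Zolotykh \cite{MZ}. Sections \ref{Modules} and \ref{Linear} treat modules and linear extensions. Section \ref{Dimension} proves the theorem on Lie algebras, and Section \ref{Hopf} returns to Hopf algebras.

\section{Preliminaries}\label{Prelim}

Throughout, $k$ is a field of characteristic zero with algebraic closure $K$. For an extension $k'$ of $k$ we write $L_{k'}=L\otimes k'$. Modules are left modules unless we say otherwise, and tensor products of modules carry the diagonal action.

\subsection{Free Lie algebras}

Let $I(L)$ be the augmentation ideal of $U(L)$. We write $f\cdot a$ for the adjoint action of $f\in U(L)$ on $a\in L$, and $\langle S\rangle$ for the subalgebra generated by $S$. The free Lie algebra on $X$ is $\fL(X)$, and $*$ is the free product. A \emph{basis} of a free Lie algebra is a free generating set, and a \emph{free factor} is a subalgebra generated by part of a basis. We use the following standard facts (see \cite{Bo,Co,Re}).
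\begin{description}
\item[(F1)] The algebra $U(L)$ is a domain. For a subalgebra $B\subseteq L$, it is free over $U(B)$ on either side, with a basis containing $1$, and $L\cap U(L)B=B$. The $L$-module $M\otimes N$ is free whenever $N$ is free. For a $B$-module $M$ and an $L$-module $N$,
\[
U(L)\otimes_{U(B)}(M\otimes N)\cong (U(L)\otimes_{U(B)}M)\otimes N.
\]
\item[(F2)] Subalgebras of free Lie algebras are free (Shirshov--Witt). In a positively graded free Lie algebra $F$, homogeneous elements that give a linear basis of $F/[F,F]$ form a basis of $F$. Also $L*\fL(Z)=L\ltimes\fL(U(L)Z)$, where $U(L)Z$ is the free module on $Z$.
\item[(F3)] Submodules of free modules over a free associative algebra are free (Cohn). Hence finitely generated submodules of finitely presented modules are finitely presented.
\item[(F4)] If $L=\fL(X)/R$, there is an exact sequence
\[
0\longrightarrow R/[R,R]\longrightarrow U(L)^{(X)}\longrightarrow I(L)\longrightarrow 0.
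\]
In particular, a subset of $L$ that is left linearly independent over $U(L)$ is a basis of the subalgebra it generates.
\end{description}

\begin{lemma}\label{Filtered}
Grade a free Lie algebra $F$ by giving the elements of a basis degrees in $\mathbb{Z}_{\geq0}$. Let $L$ have an exhaustive Lie filtration $L_0\subseteq L_1\subseteq\cdots$ such that $\gr L$ is isomorphic to a graded subalgebra of $F$. Then $\gr L$ has a homogeneous basis, and any lift of it is a basis of $L$.
\end{lemma}
\begin{proof}
The components of greatest length of the elements of $\gr L$ span a subalgebra of $F$ that is graded by both length and degree. By (F2) it has a bihomogeneous basis. Lifts of a homogeneous basis of an associated graded Lie algebra always form a basis. Lift first to homogeneous elements of $\gr L$, and then to $L$.
\end{proof}

\subsection{Cocycles}

A \emph{cocycle} from $L$ to a module $N$ is a linear map $\psi$ with $\psi([a,b])=a\psi(b)-b\psi(a)$. Cocycles are the same as module maps $I(L)\to N$, and we extend them to $U(L)$ by $\psi(1)=0$. The kernel of $\psi$ in $L$ is a subalgebra. A cocycle may be prescribed freely on a basis of a free Lie algebra, or on the factors of a free product. The cocycles $L\to U(L)$ form a right $U(L)$-module.

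For $w\in N$ let $\xi_w(a)=aw$. We say $\psi$ is \emph{inner on} a subalgebra $C$ if it agrees there with some $\xi_w$. Writing $\Delta f=\sum f'\otimes f''$, induction on the length of $f\in U(L)$ gives
\begin{equation}\label{Leibniz}
\psi(f\cdot y)=f\psi(y)-\sum (f'\cdot y)\psi(f'')\qquad\text{for $y\in L$.}
\end{equation}
In particular, $\psi(f\cdot y)=f\psi(y)$ if $f\in U(A)$ and $\psi(A)=0$.

Suppose $B\subseteq L$ and $N$ is free over $U(B)$. Composing $\psi|_B$ with the coordinate functions gives cocycles $B\to U(B)$, the \emph{coordinates} of $\psi$ on $B$. The cocycle $\psi$ is inner on a finitely generated $C\subseteq B$ if and only if all its coordinates are. If $N=U(L)$, we use a basis containing $1$, so the \emph{coordinate at $1$} fixes the values that lie in $U(B)$. In the same way, a cocycle defined over an extension of $k$ has coordinates defined over $k$.

\subsection{Cohomological dimension}

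The condition $\cd(L)\leq1$ means that $I(L)$ is projective. By (F1) it passes to subalgebras. It holds for free Lie algebras, and it is preserved by free products and field extensions. It also implies that $U(L)$ is hereditary, since any module $M$ has the projective resolution $0\to I(L)\otimes M\to U(L)\otimes M\to M\to0$.

\section{Free factors}\label{Factors}

In this section $F$ is a free Lie algebra of finite rank, and cocycles take values in $U(F)$ unless another module is named. Corollary \ref{Closure} is a form of the rank theorem of Mikhalev and Zolotykh \cite{MZ}. We follow their idea of varying the degrees of the generators to prove a version for several subalgebras, in the spirit of Whitehead's lemma for free groups.

\begin{lemma}\label{GradedStep}
Grade $F=\fL(X)$ by giving the elements of $X$ positive real degrees.
\begin{enumerate}
\item[(a)] Fix real numbers $d_i$. Suppose a system $\sum_i a_{ri}b_i=0$ over $U(F)$ has a nonzero solution with each $b_i$ homogeneous of degree $d+d_i$. Then it has such a solution, possibly for another $d$, in which some $b_i=1$.
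\item[(b)] Let $\varphi$ be a homogeneous cocycle with $\varphi(z)=1$ for some $z\in X$. Then $F$ has a homogeneous basis $X'$, containing $z$ and $X\cap\ker\varphi$, such that $\ker\varphi\subseteq\langle X'-\{z\}\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If no $b_i$ is a nonzero scalar, write $b_i=\sum_{x\in X}b_{ix}x$. For each $x$, the $b_{ix}$ form a solution with shorter words, and one of these solutions is nonzero. Iterate.

(b) Define a derivation $D$ of $F*\fL(y)$ by $D(y)=0$ and $D(a)=\varphi(a)\cdot y$ for $a\in F$. It lowers the total degree in $X$ by $\deg z$, so it is locally nilpotent. Let $g:F\to F$ be $\exp D$ followed by the substitution $y\mapsto -z$. Then $g$ preserves degrees, fixes $\ker\varphi$ pointwise, and sends $z$ to $0$. For $x\in X$ we have $g(x)\in x+kz+[F,F]$. By (F2), $X'=\{z\}\cup g(X-\{z\})$ is a basis, and $\ker\varphi\subseteq g(F)=\langle X'-\{z\}\rangle$.
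\end{proof}

\begin{proposition}\label{Whitehead}
Let $C_1,\ldots,C_n$ be nonzero finitely generated subalgebras of $F$. There is a decomposition $F=G_0*G_1*\cdots*G_l$ such that each $C_i$ lies in some $G_j$ with $j\geq1$, and every cocycle that is inner on each $C_i$ is inner on each $G_j$ with $j\geq1$.
\end{proposition}
\begin{proof}
We induct on $n$ and then on the rank. For $n=0$ take $G_0=F$. If every cocycle in question is inner, take $G_1=F$. Otherwise let $\psi$ be a non-inner one. It suffices to write $F=F'*F''$ with nonzero factors and with each $C_i$ in one factor, for then we apply induction to $F'$ and $F''$ and take coordinates.

Let $F=G_0*\cdots*G_l$ be a decomposition for $C_1,\ldots,C_{n-1}$. Subtracting an inner cocycle, we may assume $\psi(C_n)=0$. We have $\psi\neq0$, and $\psi=\xi_{w_j}$ on $G_j$ for $j\geq1$. Fix bases $X_j$ of these $G_j$, and a finite set $S$ generating $C_n$. Consider all $Z$ such that $X=X_1\sqcup\cdots\sqcup X_l\sqcup Z$ is a basis of $F$. Call the nonempty $X_j$ and the singletons of $Z$ the \emph{blocks}. If for some $Z$ the elements of $S$ involve no letter of some block, that block generates a suitable $F''$. Assume this never happens.

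A \emph{weighting} is a choice of $Z$ together with degrees $\omega(x)\geq\epsilon$ for $x\in X$, constant on blocks, such that the elements of $S$ have degree at most $1$. Fix $\epsilon>0$ small enough that a weighting exists. In any weighting, $\omega\leq1$ and the words occurring in $S$ have length at most $1/\epsilon$. Only finitely many sets of multidegrees can therefore occur, and the possible vectors $\omega$ form a finite union of compact polytopes. Choose a weighting that maximizes $\sum_x\omega(x)$, and let $\ov S$ be the set of degree $1$ components of the elements of $S$. We will find a homogeneous basis, containing the $X_j$, in which $\ov S$ misses a block. Then $\omega$ can be increased on that block, a contradiction.

Let $\partial_z$, for $z\in Z$, be the cocycle that is $1$ on $z$ and $0$ on the rest of $X$. Let $\pi_j$ be the cocycle that is $\xi_1$ on $X_j$ and $0$ on the rest of $X$. Then
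\[
\sum_{z\in Z}\partial_z(c)\psi(z)+\sum_{j\geq1}\pi_j(c)w_j=0\qquad\text{for $c\in S$.}
\]
Let $d$ be the largest of the numbers $\deg\psi(z)-\omega(z)$ and $\deg w_j$. Take components of degree $d+1$ and apply Lemma \ref{GradedStep} (a). We obtain a homogeneous cocycle $\varphi$ with $\varphi(\ov S)=0$ and $\varphi=\xi_{\lambda_j}$ on $G_j$, for which one of the following holds.
\begin{description}
\item[Case $\varphi(z)=1$ for some $z\in Z$.] Then $\varphi$ has negative degree, so all $\lambda_j=0$. Lemma \ref{GradedStep} (b) gives the required basis.
\item[Case $\lambda_j=1$ for some $j$.] Then $\varphi$ has degree $0$, and all the $\lambda_j$ are scalars. Let $T$ be the union of $\ov S$ and the $X_j$ with $\lambda_j=0$. Among the subalgebras generated by part of a homogeneous basis and containing $T$, let $F_0$ have least rank. If $\varphi(F_0)\neq0$, a homogeneous component of a coordinate of $\varphi$ is a nonzero cocycle on $F_0$ that kills $T$. Lemma \ref{GradedStep} would then shrink $F_0$. Thus $\varphi(F_0)=0$.

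Extend the $X_j$ with $\lambda_j=0$ to a homogeneous basis $X_0$ of $F_0$. The map induced by $\varphi$ on $F/[F,F]=I(F)/I(F)^2$ kills $X_0$ and multiplies $X_j$ by $\lambda_j$. Hence $X_0$ and the $X_j$ with $\lambda_j\neq0$ are jointly independent modulo $[F,F]$. By (F2) they extend to a homogeneous basis, in which $\ov S$ misses the blocks $X_j$ with $\lambda_j\neq0$. \qedhere
\end{description}
\end{proof}

\begin{corollary}\label{Closure}
Let $C$ be a finitely generated subalgebra of $F$.
\begin{enumerate}
\item[(a)] There is a free factor $\ov C\supseteq C$ such that every cocycle from $F$ to a free module that kills $C$ also kills $\ov C$.
\item[(b)] Suppose $y_1,\ldots,y_p\in F$, and $\theta_1,\ldots,\theta_p$ are cocycles that kill $C$ and satisfy $\theta_i(y_j)=\delta_{ij}$. Then $F=F'*\fL(y_1,\ldots,y_p)$ with $C\subseteq F'$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) For $C\neq0$, use Proposition \ref{Whitehead} with $n=1$ and the fact that $U(F)$ is a domain.

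(b) The $\theta_i$ kill $\ov C$. So a basis of $\ov C$, together with the $y_j$, is a basis of a free direct summand $J$ of $I(F)$. By (F4) these elements freely generate a subalgebra $G$. Since $J$ is an intersection of kernels of maps $I(F)\to U(F)$, part (a) gives $\ov G\subseteq F\cap J=G$. Thus $G$ is a free factor.
\end{proof}

The next consequence is needed only when $k$ is not algebraically closed.

\begin{corollary}\label{Untwist}
Let $A,C_1,\ldots,C_n$ be finitely generated subalgebras of $F$, let $R\in F^s$, and let $e\in U(A)^s$. Suppose some cocycle $\psi$ with $\psi(A)=0$ and $\psi(R)=e$ is inner on each $C_i$. Then some cocycle $\psi'$ with $\psi'(A)=0$ and $\psi'(R)=e$ kills each $C_i$.
\end{corollary}
\begin{proof}
We may assume that $C_0=\langle A,R\rangle$ and all the $C_i$ are nonzero. Apply Proposition \ref{Whitehead} to $C_0,\ldots,C_n$. Let $G$ be the factor containing $C_0$, and renumber so that the $C_i$ in $G$ are $C_0,\ldots,C_m$. Extending by zero shows that
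\begin{equation}\label{Rigid}
\text{a cocycle $G\to U(G)$ that kills $C_0$ and is inner on $C_1,\ldots,C_m$ is zero.}
\end{equation}
Let $\psi_0$ be the coordinate at $1$ of $\psi$ on $G$. It suffices to show that $\psi_0$ kills $C_1,\ldots,C_m$, since we may then extend it by zero. Suppose instead that $\psi_0=\xi_w$ on $C_1$, with $w\neq0$.

Extend $\psi_0$ to a cocycle $\theta$ on $G^+=G*\fL(y)$ by $\theta(y)=1$. It kills $C_0^+=\langle A,R-e\cdot y\rangle\neq0$. Apply Proposition \ref{Whitehead} in $G^+$ to $C_0^+,C_1,\ldots,C_m$, and let $H$ be the factor containing $C_0^+$. Then $\theta(H)=0$, so $C_1$ lies in another factor. Let $\pi$ be the cocycle that is $0$ on $H$ and $\xi_1$ on the other factors. Its values lie in $I(G^+)$, and $\pi(R)=e\pi(y)$.

Setting $y=0$ in the values of $\pi$ gives a cocycle $\pi_0:G\to U(G)$ with $\pi_0(A)=0$ and $\pi_0(R)=eg$, where $g\in I(G)$. By (\ref{Rigid}), $\pi_0=\psi_0g$. Evaluating on $C_1$ gives $1=wg$, which is impossible for $g\in I(G)$.
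\end{proof}

\section{Modules over free algebras}\label{Modules}

\subsection{Finite presentations}

We begin with a standard linearization (compare \cite{Co}) and a module version of Howson's intersection theorem. Let $U=k\langle X\rangle$ with $X$ finite, filtered by length.

\begin{lemma}\label{Lattice}
A finitely presented $U$-module $M$ has a finite dimensional generating subspace $V$ with the following properties.
\begin{enumerate}
\item[(a)] For the filtration $M_j=U_{\leq j}V$, multiplication $kX\otimes\gr_jM\to\gr_{j+1}M$ is bijective for $j\geq1$.
\item[(b)] If $\Hom_U(M,U)=0$, then $V$ is spanned by the $v_x$ that occur in relations $\sum_{x\in X}xv_x+v_0=0$ with $v_x,v_0\in V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By adding generators, we can write $M=(U\otimes V)/UR$ for a subspace $R\subseteq U_{\leq1}\otimes V$. Choose $\dim V$ minimal. Then $R\cap V=0$, so $R$ maps isomorphically onto its space of leading terms $\ov R\subseteq kX\otimes V$. The map $U\otimes\ov R\to U\otimes V$ is injective, so $\gr M=(U\otimes V)/U\ov R$. This gives (a).

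Suppose a nonzero $f\in V^*$ kills all the $v_x$. If $f$ also kills every $v_0$, it defines a nonzero map $M\to U$. Otherwise some relation expresses a vector $v_0\notin\ker f$ in terms of $X\ker f$. Substituting this expression gives a presentation of the same kind on $\ker f$, contrary to minimality.
\end{proof}

\begin{lemma}\label{Howson}
Let $A$ be a finitely generated subalgebra of $\fL(X)$, and let $\cE$ be a finitely generated right submodule of $U^s$. Then $\cE\cap U(A)^s$ is a finitely generated right $U(A)$-module.
\end{lemma}
\begin{proof}
Filter $Q=U^s/\cE$ by the right-handed version of Lemma \ref{Lattice}, and filter $A$ by length. By Lemma \ref{Filtered}, $\gr A$ is free of finite rank. The module $\gr_{\geq1}Q$ is free over $U$, hence over $U(\gr A)=\gr U(A)$. So $\Tor_1^{U(\gr A)}(\gr Q,k)$ embeds in the finite dimensional space $\Tor_1^{U(\gr A)}(\gr_0Q,k)$.

Thus $\gr Q$ has a graded presentation over $\gr U(A)$ with finitely many relations. Lifting it shows that, over $U(A)$, the module $Q$ is the direct sum of a finitely presented module and a free module. By (F3), the image of $U(A)^s$ in $Q$ is finitely presented.
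\end{proof}

\subsection{Symmetries}

Let $B$ be a Lie algebra over $k$. A $B$-module has \emph{width at most $\rho$} if it is isomorphic to
\begin{equation}\label{Width}
U(B_{k'})\otimes_{U(A)}M_0,
\end{equation}
where $k'$ is a finite extension of $k$, $A\subseteq B_{k'}$ is a free $k'$-subalgebra of rank at most $\rho$, and $M_0$ is a finitely presented $U(A)$-module. The bound is preserved by inducing to a larger Lie algebra, and by restricting scalars along a finite field extension.

A cocycle $\psi:A\to U(A)$ is a \emph{symmetry} of an $A$-module $M$ if there is a linear map $\eta:M\to M\otimes U(A)$ with
\begin{equation}\label{Connection}
\eta(am)=a\eta(m)-m\otimes\psi(a)\qquad\text{for $a\in A$, $m\in M$.}
\end{equation}
For example, $\xi_w$ is always a symmetry, with $\eta(m)=m\otimes w$.

\begin{proposition}\label{Symmetry}
Let $A$ be free of finite rank $\rho$, and let $M$ be a finitely presented $A$-module with a non-inner symmetry. Then $M$ has a finite chain of submodules whose quotients have width at most $\rho-1$.
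\end{proposition}
\begin{proof}
Write $A=\fL(X)$ and $U=U(A)$, and note that $\rho\geq1$. Free modules of finite rank have width $0$, and symmetries pass to direct summands. By (F3) we may therefore assume $\Hom_U(M,U)=0$. Let $\psi$ be the symmetry, let $\eta$ satisfy (\ref{Connection}), and take $V$ as in Lemma \ref{Lattice}. For $f\in U^*$, put $\eta_f=(1\otimes f)\eta$.

\emph{The $\eta_f$ preserve $V$.} Let $j\geq0$ be minimal with $\eta(V)\subseteq M_j\otimes U$, and suppose $j\geq1$. Applying $\eta$ to a relation $\sum xv_x+v_0=0$ gives $\sum_x(x\otimes1)\eta(v_x)\in M_j\otimes U$. By Lemma \ref{Lattice} (a), each $\eta(v_x)$ lies in $M_{j-1}\otimes U$. The $v_x$ span $V$, a contradiction.

\emph{The $\eta_f$ commute.} Make $\widehat U=U\oplus ko$ into a module by $ao=\psi(a)$. By (\ref{Connection}), $\widehat\eta(m)=m\otimes o-\eta(m)$ is a module map $M\to M\otimes\widehat U$. Subtract from $(\widehat\eta\otimes1)\widehat\eta$ the same map with its last two tensor factors exchanged. The terms containing $o$ cancel, leaving a module map from $M$ to the free module $M\otimes U\otimes U$. This map is zero, so the $\eta_f$ commute.

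Choose a composition series $(V_i)$ of $V$ under the $\eta_f$. The submodules $UV_i$ are stable under the $\eta_f$. Consider a nonzero quotient $N=UV_i/UV_{i-1}$. It is finitely presented, and it is generated by a simple module $V'$ for the $\eta_f$. On $V'$ these operators generate a finite field extension $k'$ of $k$. Hence there are $v\in V'_{k'}$ and $w\in U_{k'}$ with $\eta(v)=v\otimes w$, such that the conjugates $v_\sigma$ under the embeddings $\sigma:k'\to K$ form a basis of $V'_K$, and the conjugates $w_\sigma$ are distinct.

Work over $k'$, and put $\psi'=\psi-\xi_w\neq0$ and $\eta'(m)=\eta(m)-m\otimes w$. These satisfy (\ref{Connection}), and $\eta'(v)=0$. Let $\eta'^{(n)}$ be the $n$-fold iterate of $\eta'$ in the first tensor factor. If $\eta'(m)=0$, induction gives
\begin{equation}\label{Iterate}
\eta'^{(n)}(a_1\cdots a_jm)=
\begin{cases}
0&\text{if $j<n$,}\\
(-1)^n\sum_{\pi\in S_n}m\otimes\psi'(a_{\pi(1)})\otimes\cdots\otimes\psi'(a_{\pi(n)})&\text{if $j=n$.}
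\end{cases}
\end{equation}
By the first case, $\eta_f-f(w_\sigma)$ is locally nilpotent on $U_Kv_\sigma$. Thus $N_K=\bigoplus_\sigma U_Kv_\sigma$, and the trace $N_{k'}\to N$ restricts to an isomorphism of $U$-modules $U_{k'}v\to N$.

Let $D=\ker\psi'\subseteq A_{k'}$, so that $\eta'$ kills $U(D)v$. Choose an ordered linear basis of a complement to $D$. Its images under $\psi'$ are linearly independent, and so are their symmetrized tensor products. Suppose $\sum_\alpha b_\alpha m_\alpha=0$, where the $b_\alpha$ are distinct ordered monomials in this basis and $m_\alpha\in U(D)v$. Applying (\ref{Iterate}) with $n$ the greatest length, and descending, shows that all $m_\alpha=0$. Hence the annihilator of $v$ is generated by elements of $U(D)$.

Finitely many of these elements suffice, and they lie in $U(C)$ for a finitely generated $C\subseteq D$. The nonzero cocycle $\psi'$ kills the free factor $\ov C$ of Corollary \ref{Closure} (a), so $\ov C$ has rank less than $\rho$. Therefore $N\cong U_{k'}v$ has width at most $\rho-1$.
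\end{proof}

\section{Linear extensions}\label{Linear}

\subsection{Construction}

Let $B$ be a Lie algebra, and let $\wt M$ be a $B$-module containing the adjoint module $B$, with quotient $M$. We call
\[
P=\fL(\wt M)\big/\big([b,m]-bm\mid b\in B,\ m\in\wt M\big)
\]
a \emph{linear extension of $B$ by $M$}. A homomorphism $P\to Q$ is a homomorphism $B\to Q$ together with an extension to a $B$-module map $\wt M\to Q$. If $M$ is a free module, then $P$ is the free product of $B$ and a free Lie algebra.

Suppose $M$ is presented by an $s\times m$ matrix $u$ over $U(B)$ with left linearly independent rows. Lifting the generators of $M$ gives
\begin{equation}\label{Presentation}
P=\big(B*\fL(Y)\big)\big/(u\cdot Y-c),\qquad\text{with $Y=(y_1,\ldots,y_m)^T$ and $c\in B^s$.}
\end{equation}
Conversely, any such $u$ and $c$ define a linear extension.

\begin{example}
Let $A\subseteq B$ be free with basis $a_1,\ldots,a_s$, and let $\delta:A\to B$ be a derivation. The HNN extension $\langle B,t\mid[t,a]=\delta(a),\ a\in A\rangle$ of \cite{LS} has the relations $a_i\cdot t=-\delta(a_i)$. It is a linear extension of $B$ by $U(B)\otimes_{U(A)}k$, a module of width at most $s$.
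\end{example}

\begin{lemma}\label{PBW}
Let $P$ be a linear extension of $B$ by $M$.
\begin{enumerate}
\item[(a)] The space $\wt M$ embeds in $P$. Put $\cU_{-1}=0$ and $\cU_n=\wt M^nU(B)+\cU_{n-1}\subseteq U(P)$. Multiplication induces isomorphisms of $B$-modules $M^{\otimes n}\otimes U(B)\cong\gr_n\cU=\cU_n/\cU_{n-1}$. In particular, these modules are free.
\item[(b)] A subalgebra of $P$ that meets $B$ trivially is free.
\item[(c)] For a submodule $M'\subseteq M$, its preimage in $\wt M$ generates a linear extension $P'\subseteq P$ of $B$ by $M'$, and $P$ is a linear extension of $P'$ by $U(P')\otimes_{U(B)}(M/M')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Order a linear basis of $\wt M$ so that it ends with a linear basis of $B$. The algebra $U(P)$ is presented by the rules $b\otimes m\to m\otimes b+bm$, for basis elements $b>m$ with $b\in B$. The only overlaps are $b\otimes b'\otimes m$, and they resolve because $\wt M$ is a module. The diamond lemma \cite{Be} gives $U(P)\cong T(M)\otimes U(B)$ as a vector space, and (a) follows.

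(b) Filter $P$ by giving $B$ degree $0$ and $\wt M$ degree at most $1$. The surjection $B\ltimes\fL(M)\to\gr P$ is injective by (a). So the associated graded of the subalgebra lies in $\fL(M)$, and Lemma \ref{Filtered} applies.

(c) The first assertion follows from (a). Let $\wt M'$ be the preimage of $M'$. Push out the inclusion $U(P')\otimes_{U(B)}\wt M'\subseteq U(P')\otimes_{U(B)}\wt M$ along the natural map to $P'$. The resulting linear extension of $P'$ has the universal property of $P$.
\end{proof}

\subsection{Freeness}

\begin{theorem}\label{LinearFree}
Let $B$ be free of finite rank, and let $P$ be a linear extension of $B$ by a module $M$ of width at most $\rho$. If $\cd(P)\leq1$, then $P$ is free of finite rank.
\end{theorem}
\begin{proof}
We induct on $\rho$. Write $M$ as in (\ref{Width}). By (F3), $M_0$ is presented by an $s\times m$ matrix $u$ over $U(A)$ with left linearly independent rows.

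Let $\sigma$ and $\tau$ range over the embeddings $k'\to K$. As subscripts, they denote conjugation followed by extension of scalars to $K$, and we write $M_\sigma$ for the conjugate of $M_0$. Then $M_K=\bigoplus_\sigma U(B_K)\otimes_{U(A_\sigma)}M_\sigma$. Lifting the generators over $k'$ in (\ref{Presentation}) gives a column $c\in B_{k'}^s$ such that
\[
P_K=F/(R_\sigma\mid\sigma),\qquad F=B_K*\fL\Big(\bigsqcup_\sigma Y_\sigma\Big),\qquad R_\sigma=u_\sigma\cdot Y_\sigma-c_\sigma.
\]
The Galois group of $K/k$ permutes these data, and $P$ is the Lie algebra of fixed points in $P_K$. Conversely, by Galois descent, any such pair $(u,c)$ defines a linear extension of $B$ over $k$. (If $k=K$, there is only one embedding.)

Let $\cE_\sigma\subseteq U(F)^s$ be the set of values $\theta(R_\sigma)$, where $\theta:F\to U(F)$ runs over the cocycles that kill every $A_\tau$ and every $R_\tau$ with $\tau\neq\sigma$. These cocycles form the kernel of a map between finitely generated free right modules, so $\cE_\sigma$ is finitely generated. By Lemma \ref{Howson},
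\[
E_\sigma=\cE_\sigma\cap U(A_\sigma)^s
\]
is a finitely generated right $U(A_\sigma)$-module. It contains $u_\sigma U(A_\sigma)^m$.

\medskip\noindent\textbf{Step 1.} \emph{We may assume that $E_\sigma=u_\sigma U(A_\sigma)^m$ for all $\sigma$.}

The Galois group permutes the $E_\sigma$. So there is a matrix $v$ over $U(A)$ such that the columns of $v_\sigma$ generate $E_\sigma$. Let $P^+$ be the linear extension defined by the matrix $(u\ \ v)$ and the column $c$. Its module has width at most $\rho$, and
\[
P_K^+=F^+/(R_\sigma^+\mid\sigma),\qquad F^+=F*\fL\Big(\bigsqcup_\sigma Y'_\sigma\Big),\qquad R_\sigma^+=R_\sigma+v_\sigma\cdot Y'_\sigma.
\]
For $y\in Y'_\sigma$, choose $\theta$ as in the definition of $\cE_\sigma$ so that $-\theta(R_\sigma)$ is the column of $v_\sigma$ indexed by $y$. Extend it to a cocycle $\theta_y$ on $F^+$ that is $1$ on $y$ and $0$ on the other new generators. Then $\theta_y$ kills every $A_\tau$ and every $R_\tau^+$.

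The subalgebra $C$ generated by the $R_\tau^+$ and the span of the new generators are both defined over $k$. Let $y_1,\ldots,y_p$ be a $k$-rational linear basis of this span. Taking linear combinations of the $\theta_y$, and then coordinates over $k$, gives cocycles dual to the $y_j$ that kill $C$. By Corollary \ref{Closure} (b), the $k$-form of $F^+$ is $F'*\fL(y_1,\ldots,y_p)$, with the $k$-form of $C$ contained in $F'$. Since $P=P^+/(y_1,\ldots,y_p)$, we obtain
\[
P^+\cong P*\fL(y_1,\ldots,y_p).
\]
Thus $\cd(P^+)\leq1$, and by (F2) it suffices to prove that $P^+$ is free.

Finally, suppose a cocycle on $F^+$ produces an element of the module $E_\sigma^+$ attached to $P^+$. Subtracting right multiples of the $\theta_y$, we may assume that it kills the new generators. Its coordinate at $1$ on $F$ then shows that the element lies in $E_\sigma$. So $E_\sigma^+$ is generated by the columns of $(u_\sigma\ \ v_\sigma)$, and we replace $P$ by $P^+$.

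\medskip\noindent\textbf{Step 2.} \emph{Either $M_0$ is free, or it has a non-inner symmetry.}

Suppose $M_0$ is not free. By (F3), $u$ has no right inverse. Fix $\sigma$, and choose $e\in U(A_\sigma)^s$ with $e\notin E_\sigma$. Let $\cU=U(P_K)$, filtered as in Lemma \ref{PBW}. The relations give an exact sequence
\[
0\longrightarrow\bigoplus_\tau\cU^s\longrightarrow\cU\otimes_{U(F)}I(F)\longrightarrow I(P_K)\longrightarrow0.
\]
Here the first map is injective because its components along the $Y_\tau$ are the matrices $u_\tau$. The sequence splits since $\cd(P)\leq1$. Hence there is a cocycle $\Phi:F\to\cU$ with $\Phi(R_\sigma)=e$ and $\Phi(R_\tau)=0$ for $\tau\neq\sigma$.

For each $\tau$, choose $w_\tau\in\cU$ so that $\Phi_\tau=\Phi-\xi_{w_\tau}$ maps $A_\tau$ into $\cU_{n_\tau}$ with $n_\tau\geq-1$ as small as possible. Let $n=\max_\tau n_\tau$. Since $R_\tau$ acts as zero on $\cU$, equation (\ref{Leibniz}) gives
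\begin{equation}\label{Key}
\Phi(R_\tau)+\kappa_\tau=u_\tau\Phi_\tau(Y_\tau)-\Phi_\tau(c_\tau),\quad\text{where}\quad(\kappa_\tau)_i=\sum_j\sum(u'_{\tau,ij}\cdot y_{\tau,j})\Phi_\tau(u''_{\tau,ij}).
\end{equation}
We have $\kappa_\tau\in\cU_{n+1}^s$, and $\kappa_\tau=0$ if $n=-1$.

\emph{Claim.} Let $q:\cU\to U(B_K)$ be $U(B_K)$-linear with $q(\cU_n)=0$, and put $e_\tau=q(\Phi(R_\tau)+\kappa_\tau)$. If $e_\tau=0$ for $\tau\neq\tau_0$ and $e_{\tau_0}\in U(A_{\tau_0})^s$, then $e_{\tau_0}\in E_{\tau_0}$.

Indeed, let $\psi:F\to U(F)$ be the cocycle that agrees with $q\Phi$ on $B_K$ and satisfies $\psi(Y_\tau)=q\Phi_\tau(Y_\tau)+Y_\tau q(w_\tau)$. Then $\psi_\tau=\psi-\xi_{q(w_\tau)}$ agrees with $q\Phi_\tau$ on $B_K$ and on $Y_\tau$. So it kills $A_\tau$, and $\psi_\tau(R_\tau)=e_\tau$ by (\ref{Key}). In particular, $\psi_{\tau_0}$ is inner on $\langle A_\tau,R_\tau\rangle$ for $\tau\neq\tau_0$. Corollary \ref{Untwist} proves the claim.

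If $n=-1$, the claim with $q(1)=1$ gives $e\in E_\sigma$, which is false. So $n\geq0$. Choose $\tau_0$ with $n_{\tau_0}=n$, and put $G=\gr_n\cU$. By Lemma \ref{PBW} (a) and (F1), each $M_\tau\otimes G$ is free over $U(A_\tau)$, and
\[
\gr_{n+1}\cU\cong M_K\otimes G\cong\bigoplus_\tau U(B_K)\otimes_{U(A_\tau)}(M_\tau\otimes G).
\]
Thus $U(A_\tau)$-bases of the modules $M_\tau\otimes G$ combine to give a $U(B_K)$-basis of $\gr_{n+1}\cU$. All the $\gr_j\cU$ are free, so each coordinate function for this basis extends to a $U(B_K)$-linear map $q$ on $\cU$ that kills $\cU_n$.

The image $\ov\kappa_\tau$ of $\kappa_\tau$ lies in $(M_\tau\otimes G)^s$, and $\Phi(R_\tau)\in\cU_0^s$. Apply the claim to each basis element of $M_{\tau_0}\otimes G$. By Step 1, we get
\begin{equation}\label{Solvable}
\ov\kappa_{\tau_0}\in u_{\tau_0}(M_{\tau_0}\otimes G)^m.
\end{equation}

By the minimality of $n_{\tau_0}$, the cocycle $A_{\tau_0}\to G$ induced by $\Phi_{\tau_0}$ is not inner. Take a non-inner coordinate of it, first for a $U(A_{\tau_0})$-basis of $G$ and then for a $k'$-basis of $K$. We obtain a non-inner cocycle $\psi:A\to U(A)$. By (\ref{Solvable}), there are $\zeta_j\in M_0\otimes U(A)$ with
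\[
\sum_ju_{ij}\zeta_j=\sum_j\sum u'_{ij}\ov y_j\otimes\psi(u''_{ij})\qquad\text{for all $i$,}
\]
where the $\ov y_j$ are the generators of $M_0$. The formula $\eta(fy_j)=f\zeta_j-\sum f'\ov y_j\otimes\psi(f'')$ defines a map on the free module that obeys the rule (\ref{Connection}) and kills the rows of $u$. It therefore descends to $M_0$, and $\psi$ is a symmetry.

\medskip\noindent\textbf{Step 3.} \emph{Conclusion.}

If $M_0$ is free, then so is $M$, and $P$ is free of finite rank. This is always the case when $\rho=0$, since the zero Lie algebra has no non-inner cocycles. Otherwise, apply Proposition \ref{Symmetry} over $k'$ and induce. This gives a finite chain in $M$ whose quotients have width at most $\rho-1$. By Lemma \ref{PBW} (c), there is a chain
\[
B=P_0\subseteq P_1\subseteq\cdots\subseteq P_r=P
\]
in which each $P_i$ is a linear extension of $P_{i-1}$ by a module of width at most $\rho-1$. Each $P_i$ has $\cd(P_i)\leq1$. By induction, they are successively free of finite rank.
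\end{proof}

\section{Cohomological dimension one}\label{Dimension}

\subsection{Ideals of codimension one}

The first lemma adapts Quillen's argument for the $K$-theory of filtered rings \cite{Qu}. Recall that a module is \emph{coherent} if it is finitely generated and its finitely generated submodules are finitely presented. Coherence is preserved by extensions and by kernels.

\begin{lemma}\label{NotPerfect}
If $L\neq0$ is finitely generated and $\cd(L)\leq1$, then $L\neq[L,L]$.
\end{lemma}
\begin{proof}
Give $U=U(L)$ its Poincar\'e--Birkhoff--Witt filtration. Let $\Lambda=\bigoplus_nU_{\leq n}h^n$ be the Rees ring, so that $\Lambda/h\Lambda$ is the polynomial ring $S=S(L)$. Since $I(L)$ is finitely generated and projective, it is isomorphic to $J=\{v\in U^m\mid ve=0\}$ for an idempotent matrix $e$. Choose $d\geq1$ so that $E=h^de$ has entries in $\Lambda$.

The ring $S$ is coherent. So $\Lambda/h^d\Lambda$, an iterated extension of copies of $S$, is a coherent module over itself. Hence $N=\{w\in\Lambda^m\mid wE\in h^d\Lambda^m\}$ is finitely generated. Since $E^2=h^dE$, the map $w\mapsto w-wE/h^d$ sends $N$ onto $\{v\in\Lambda^m\mid vE=0\}$, which is the Rees module of $J$. Thus $\gr J$ is a nonzero finitely generated submodule of $S^m$.

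The module $\gr J$ is defined over a polynomial ring in finitely many variables. It therefore has a finite graded free resolution, with finite ranks $b_i$ satisfying $\sum_i(-1)^ib_i=\operatorname{rank}\gr J>0$. This lifts to a free resolution of $J$ with the same ranks, which splits because $J$ is projective. Tensoring with $k$ gives $\dim L/[L,L]=\sum_i(-1)^ib_i>0$.
\end{proof}

The next proof begins like the splitting theorem of Bieri and Strebel for groups \cite{BS}.

\begin{proposition}\label{CodimOne}
Let $P$ be finitely generated with $\cd(P)\leq1$. If $P$ has a free ideal $N$ of codimension one, then $P$ is free.
\end{proposition}
\begin{proof}
Choose generators $t,y_1,\ldots,y_m$ of $P$ with $t\notin N$ and $y_j\in N$. Write $P=F/R$, with $F$ free on these letters, and let $\delta=\operatorname{ad}t$. The sequence in (F4) splits, so $R/[R,R]$ is generated by the classes of finitely many $r_1,\ldots,r_l\in R$. These lie in the ideal of $F$ generated by the $y_j$. For some $n\geq1$, they are therefore Lie polynomials in the $\delta^iy_j$ with $i\leq n$.

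Inside $N$, let $A=\langle\delta^iy_j\mid i<n\rangle$ and $B=\langle\delta^iy_j\mid i\leq n\rangle$. Both are free of finite rank. Let $\wt P$ be the HNN extension of $B$ along $\delta:A\to B$. There are surjections $F\to\wt P\to P$, and the $r_i$ vanish in $\wt P$. So the kernel $H$ of $\wt P\to P$, which is the image of $R$, satisfies $H=[H,H]$. Also $H\cap B=0$, so $H$ is free by Lemma \ref{PBW} (b). Hence $H=0$, and Theorem \ref{LinearFree} applies to $P=\wt P$.
\end{proof}

\subsection{Short elements}\label{Short}

\begin{proposition}\label{ShortElements}
Let $L$ be finitely generated with $\cd(L)\leq1$. There is a finite dimensional subspace $W\subseteq L$ with the following property: if $B\subseteq L$ is a subalgebra and $\langle B\cap W\rangle$ is free, then $B$ is free.
\end{proposition}
\begin{proof}
Let $x_1,\ldots,x_m$ generate $L$. Filter $L$ and $U=U(L)$ by length in these generators, writing $L_n$ and $U_n$ for the terms. Since $I(L)$ is projective, there are cocycles $\varphi_i:L\to U$ with
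\[
a=\sum_i\varphi_i(a)x_i\qquad\text{for $a\in L$.}
\]
Choose $d\geq0$ with all $\varphi_i(x_j)\in U_{d+1}$, so that $\varphi_i(L_n)\subseteq U_{n+d}$. Put $W=L_{d+1}$.

Given $B$, choose a linear basis of $L$ that contains linear bases of each $L_n$ and each $B\cap L_n$. The ordered monomials $b_\alpha$ in the basis elements outside $B$ have degrees $d_\alpha$, and
\[
U_n=\bigoplus_\alpha U(B)_{n-d_\alpha}b_\alpha,
\]
where $U(B)_j$ is spanned by the products of elements of $B$ with total degree at most $j$. The coordinates $\varphi_{i\alpha}$ of $\varphi_i$ on $B$ thus satisfy
\begin{equation}\label{Lowering}
\varphi_{i\alpha}(B\cap L_n)\subseteq U(B)_{n+d-d_\alpha}.
\end{equation}
Let $B_0$ be the common kernel of the $\varphi_{i\alpha}$ with $d_\alpha>d$, and let $\pi:U\to U(B)$ be the coordinate at $1$. For $b\in B_0$,
\[
b=\pi(b)=\sum_i\sum_{d_\alpha\leq d}\varphi_{i\alpha}(b)\,\pi(b_\alpha x_i),\qquad\text{with}\quad\pi(b_\alpha x_i)\in I(B)\cap U(B)_{d+1}\subseteq U(B)(B\cap W).
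\]
By (F1), $B_0\subseteq\langle B\cap W\rangle$. So $B_0$ is free.

Take new letters $Z=\{z_{i\alpha}\mid d_\alpha>d\}$, and define a derivation $D$ of $B*\fL(Z)$ by
\[
D(Z)=0\qquad\text{and}\qquad D(b)=\sum_i\sum_{d_\alpha>d}\varphi_{i\alpha}(b)\cdot z_{i\alpha}\quad\text{for $b\in B$.}
\]
Extend the filtration of $B$ by putting $Z$ in degree $0$. By (\ref{Lowering}), $D$ strictly lowers this filtration, so it is locally nilpotent.

The subspaces $B\cap\ker D^{j+1}$ therefore form a new exhaustive Lie filtration of $B$, whose zeroth term is $B_0$. Sending the class of $b$ in degree $j$ to $D^j(b)/j!$ embeds the associated graded Lie algebra in $B*\fL(Z)$, graded by the number of letters from $Z$. The image lies in
\[
B_0\ltimes\fL(U(B)Z)=B_0*\fL(Z'),
\]
where $Z'$ is a basis of $U(B)Z$ over $U(B_0)$. This Lie algebra is free, so $B$ is free by Lemma \ref{Filtered}.
\end{proof}

\begin{corollary}\label{FinitelyGenerated}
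If $L$ is finitely generated and $\cd(L)\leq1$, then $L$ is free.
\end{corollary}
\begin{proof}
Suppose not. Take $W$ as in Proposition \ref{ShortElements}, and choose a non-free subalgebra $B$ with $\dim(B\cap W)$ minimal. Then $P=\langle B\cap W\rangle$ is finitely generated and not free. By Lemma \ref{NotPerfect}, it has an ideal $N$ of codimension one. Since $B\cap W$ generates $P$, the space $N\cap W$ is strictly smaller than $B\cap W$. So $N$ is free, contradicting Proposition \ref{CodimOne}.
\end{proof}

\subsection{Arbitrary generating sets}

We remove finite generation by decomposing the augmentation ideal, as Swan did for groups \cite{Sw}. We use Albrecht's theorem \cite{Al} that a projective module over a semihereditary ring is a direct sum of finitely generated modules.

\begin{theorem}\label{MainLie}
A Lie algebra $L$ over a field of characteristic zero is free if and only if $\cd(L)\leq1$.
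\end{theorem}
\begin{proof}
Suppose $\cd(L)\leq1$, and write $U=U(L)$ and $I=I(L)$. Call $X\subseteq L$ \emph{split} if it is a basis of a free direct summand of $I$. We first show that if $X$ is split and $S\subseteq L$ is finite, then there is a finite $X_2\subseteq L$ such that $X\cup X_2$ is split and $S\subseteq U(X\cup X_2)$.

Write $I=UX\oplus T$. Choose a finite $X_1\subseteq X$ and a finitely generated direct summand $T_1$ of $T$ such that $J=UX_1\oplus T_1$ contains $S$. Choose a finitely generated subalgebra $B\supseteq X_1\cup S$ with $J\subseteq UB$. It is free by Corollary \ref{FinitelyGenerated}. Let $\ov C$ be the free factor of $B$ that Corollary \ref{Closure} (a) attaches to $C=\langle X_1\cup S\rangle$.

The summand $J$ is an intersection of kernels of maps $I\to U$, so $\ov C\subseteq J$. The module $U\ov C$ is a direct summand of $UB$, and hence of $J$. Since $X_1$ is split, it has dual cocycles on $\ov C$. By Corollary \ref{Closure} (b), it extends to a basis $X_1\sqcup X_2$ of $\ov C$. This $X_2$ has the required properties.

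Now write $I=\bigoplus_\lambda I_\lambda$ with each $I_\lambda$ finitely generated. By Zorn's lemma, there is a maximal split set $X$ such that $UX$ is a sum of some of the $I_\lambda$. Suppose some $I_\mu$ is missing. The first part of the proof gives split sets $X=X^0\subseteq X^1\subseteq\cdots$, each obtained by adding finitely many elements, such that $UX^{n+1}$ contains $I_\mu$ and every $I_\lambda$ in which an element of $X^n$ has a nonzero component. Their union is a basis of a sum of modules $I_\lambda$, contradicting maximality.

Thus $UX=I$. By (F1), $X$ generates $L$, and by (F4) it does so freely.
\end{proof}

\section{Free cocommutative Hopf algebras}\label{Hopf}

We now return to the classification problem. No grading or filtration is assumed.

\begin{theorem}\label{MainHopf}
Let $\cH$ be a cocommutative Hopf algebra over a field of characteristic zero. If $\cH$ is free as an algebra, then it is freely generated by a set of primitive elements. Two such Hopf algebras are isomorphic if and only if they have the same number of free generators.
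\end{theorem}
\begin{proof}
The units of the free algebra $\cH_K$ are scalars, so its only grouplike element is $1$. A cocommutative coalgebra over $K$ is pointed. Hence $\cH_K$ and $\cH$ are connected as coalgebras, and the Cartier--Kostant theorem \cite[Section 5.6]{Mo} gives $\cH=U(L)$ with $L=\prim(\cH)$. By (F3), $I(L)$ is a free module. So $L$ is free by Theorem \ref{MainLie}, and a basis of $L$ freely generates $\cH$.

After subtracting scalars, any free generating set of $\cH$ lies in $I(L)$ and gives a linear basis of $I(L)/I(L)^2$. All free generating sets therefore have the same cardinality, and the second assertion follows.
\end{proof}

\begin{corollary}
For a Lie algebra $L$ in characteristic zero, the following are equivalent: $L$ is free; $U(L)$ is a free associative algebra; every left ideal of $U(L)$ is free; $U(L)$ is hereditary.
\end{corollary}
\begin{proof}
Each condition implies the next, and the last implies $\cd(L)\leq1$.
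\end{proof}

If $\cH$ is also graded and connected, then (F2) lets us choose the primitive generators homogeneous. If there are $a_n<\infty$ of them in degree $n$, the Hilbert series of $\cH$ is $(1-\sum_na_nt^n)^{-1}$. This recovers \cite[Theorem 12]{AT}.

\begin{remark}
Neither of the remaining hypotheses in Theorem \ref{MainHopf} can be dropped. The algebra $k\langle x,y,z\rangle$, with $x$ and $y$ primitive and $\Delta z=z\otimes1+x\otimes y+1\otimes z$, is a Hopf algebra that is not generated by primitives. In positive characteristic, a free algebra can carry non-isomorphic cocommutative Hopf structures, even graded ones \cite{Ku}. Theorem \ref{MainLie} fails in characteristic $p>2$ by \cite{MUZ}, and our arguments do not decide Bourbaki's question in characteristic $2$.
\end{remark}

\end{document}
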